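# The complex S-inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Pełczyński's conjecture: among closed convex circled subsets of $\mathbb C^n$ with a given Gaussian measure, cylinders grow most slowly under dilation. We also show that they are the only extremizers. The conjecture follows from a sharp distributional inequality for all plurisubharmonic functions of logarithmic growth. This inequality also gives the S-inequality for balanced pseudoconvex domains, and the optimal comparison of Gaussian moments of vector-valued holomorphic polynomials.

## 1. Introduction

Let $\nu_n$ be the Gaussian measure on $\mathbb C^n$ with density $\pi^{-n}e^{-|z|^2}$. The choice of variance plays no role in the results. A set $K$ is *circled* if $e^{i\alpha}K=K$ for all real $\alpha$. A *cylinder* is a set $\{|\ell|\le 1\}$, where $\ell\neq0$ is a complex linear functional. The *complex S-inequality* for $K$ is the statement

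$$1-\nu_n(tK)\le \bigl(1-\nu_n(K)\bigr)^{t^2}\qquad (t\ge1). \tag{S}$$

Cylinders give equality. Thus (S) says that $\nu_n(tK)\ge\nu_n(tC)$ whenever $C$ is a cylinder with $\nu_n(C)=\nu_n(K)$.

### Previous results

Latała and Oleszkiewicz [LO] proved the real S-inequality, in which symmetric convex sets are compared with strips. Pełczyński conjectured that (S) holds for all closed convex circled sets; see [Tk, NT2]. To my knowledge, the best previous results are the following.

* Tkocz [Tk] proved (S) for convex circled $K$ as long as $\nu_n(tK)\le c$, for a certain constant $c>0.64$. Without restriction on the measure, he proved (S) with $(3t-2)K$ in place of $tK$.
* Nayar and Tkocz [NT1] proved (S) for closed *complete Reinhardt* sets. These are the sets that contain, with each $z$, every $w$ such that $|w_j|\le|z_j|$ for all $j$. In [NT2] they treated other product measures, under the corresponding coordinatewise hypothesis.

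### New results

The Lelong class $\mathcal L(\mathbb C^n)$ consists of the plurisubharmonic functions $u$ satisfying $u(z)\le\log^+|z|+C_u$. We allow $u\equiv-\infty$.

**Theorem 1.** *For every $u\in\mathcal L(\mathbb C^n)$, $a\in\mathbb R$ and $t\ge1$,*

$$\nu_n(u>a+\log t)\le \nu_n(u>a)^{t^2}. \tag{1}$$

Equality holds for $u=\log|z_1|$. No symmetry, homogeneity or convexity is assumed.

**Theorem 2.** *Inequality (S) holds in each of the following cases.*

*(a) $K$ is closed, convex and circled. If moreover $0<\nu_n(K)<1$ and equality holds for some $t>1$, then $K$ is a cylinder.*

*(b) $K$ is a pseudoconvex domain that is balanced, meaning that $\lambda K\subset K$ for $|\lambda|\le1$.*

*(c) $K=\{(z^1,\dots,z^k)\in\mathbb C^{n_1}\times\dots\times\mathbb C^{n_k}:(h_1(z^1),\dots,h_k(z^k))\in D\}$. Here $\log h_j$ is plurisubharmonic, $h_j(\lambda z)=|\lambda|h_j(z)$ for $\lambda\in\mathbb C$, and $D\subset[0,\infty)^k$ is a Borel set that is downward closed in the coordinatewise order.*

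Part (a) is Pełczyński's conjecture, together with its equality case. The main theorem of [NT1] is contained in the case $n_1=\dots=n_k=1$ of part (c).

For $f\geq 0$ write $\|f\|_p=(\int f^p\,d\nu_n)^{1/p}$, and put $c_p=\Gamma(1+p/2)^{1/p}$. Both are defined by continuity at $p=0$.

**Theorem 3.** *If $u\in\mathcal L(\mathbb C^n)$ and $u\not\equiv-\infty$, then $p\mapsto\|e^u\|_p/c_p$ is nonincreasing on $(-2,\infty)$. In particular, let $P\ne0$ be a holomorphic polynomial of degree at most $d$, where $d\ge1$, with values in a complex normed space. Then for $-2/d<p<q$,*

$$\Bigl(\int\|P\|^q\,d\nu_n\Bigr)^{1/q}\le\frac{\Gamma(1+dq/2)^{1/q}}{\Gamma(1+dp/2)^{1/p}}\Bigl(\int\|P\|^p\,d\nu_n\Bigr)^{1/p}. \tag{2}$$

*Equality holds for $P=z_1^d$.*

For $d=1$ this gives the best constants in the Khinchin–Kahane inequality for complex Gaussian sums. For example, the constant for $(p,q)=(1,2)$ is $2/\sqrt\pi$, whereas [LO] gives $\sqrt{\pi/2}$. For scalar homogeneous polynomials, Janson's hypercontractivity theorem [J] gives (2) for $p>0$ with the larger constant $(q/p)^{d/2}$, and the sharp constant for $p=2$ follows from Lieb and Solovej [LiS]. Theorem 1 can be viewed as a sharp complex Gaussian version of the Carbery–Wright inequalities [CW].

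### Method

The main work is in one complex dimension (Section 2). We first prove an isoperimetric inequality in the Gaussian plane for which centered discs are extremal. It uses a weighted form of Hélein's calibration [H]. We integrate this inequality along the level sets of the torsion function, in the tradition of [Ta, NiT]. We then compare the torsion function pointwise with the exterior Green function.

Section 3 reduces the general case to Gaussian measures on complex affine lines. The idea comes from the localization method of Lovász and Simonovits [LoS] and from Klartag's complex version [K] of Eldan's stochastic localization [E]. We prove the version we need directly.

## 2. The planar inequality

Write $\nu=\nu_1$ and $g(z)=e^{-|z|^2}$. Area and arc length are denoted by $dA$ and $ds$, and $\partial,\bar\partial$ are the Wirtinger derivatives, so that $\Delta=4\partial\bar\partial$.

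A *smooth set* is a nonempty bounded open set $E\subset\mathbb C$ with $C^\infty$ boundary, lying locally on one side of its boundary. It need not be connected. Its exterior is $\Omega=\mathbb C\setminus\overline E$. Define

$$Q(E)=\nu(\Omega),\qquad L(E)=\frac1{2\pi}\int_{\partial E}g\,ds,$$

$$W(E)=\int_E(1-|z|^2)\,d\nu=\int_\Omega(|z|^2-1)\,d\nu .$$

### 2.1. An isoperimetric inequality

**Lemma 4.** *Every smooth set satisfies $L(E)^2\ge Q(E)W(E)$. The inequality is strict unless $E$ is a disc centered at $0$.*

*Proof.* Orient $\partial\Omega$ as the boundary of $\Omega$, and put

$$I=\int_{\partial\Omega}\int_{\partial\Omega}g(z)g(w)\,\frac{\bar z-\bar w}{z-w}\,dz\,dw .$$

The quotient has modulus one, so $|I|\le4\pi^2L(E)^2$.

For fixed $w$, apply Stokes' formula $\int_{\partial\Omega}F\,dz=2i\int_\Omega\bar\partial F\,dA$. The integrand is bounded near $z=w$ and its $\bar\partial$-derivative is $O(|z-w|^{-1})$, so excising a small disc around $w$ produces no extra term. Gaussian decay removes the term at infinity. By Fubini's theorem,

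$$I=2i\int_\Omega g(z)\int_{\partial\Omega}\frac{\phi_z(w)}{z-w}\,dw\,dA(z),\qquad \phi_z(w)=g(w)\bigl(1-z(\bar z-\bar w)\bigr).$$

We have $\phi_z(z)=g(z)$ and $\bar\partial_w\phi_z(w)=g(w)\bigl(z-w+zw(\bar z-\bar w)\bigr)$. For $z\in\Omega$, the Cauchy–Pompeiu formula therefore gives

$$\int_{\partial\Omega}\frac{\phi_z(w)}{z-w}\,dw=-2\pi i\,g(z)+2i\int_\Omega g(w)\Bigl(1+zw\frac{\bar z-\bar w}{z-w}\Bigr)dA(w).$$

Consequently

$$\frac I{4\pi^2}=\int_\Omega g\,d\nu-\iint_{\Omega\times\Omega}\Bigl(1+zw\frac{\bar z-\bar w}{z-w}\Bigr)d\nu(z)\,d\nu(w).$$

Now $\operatorname{Re}\bigl(zw(\bar z-\bar w)^2\bigr)=(|z|^2+|w|^2)\operatorname{Re}(z\bar w)-2|z|^2|w|^2$. Substituting $2\operatorname{Re}(z\bar w)=|z|^2+|w|^2-|z-w|^2$, we obtain

$$\operatorname{Re}\Bigl(zw\frac{\bar z-\bar w}{z-w}\Bigr)=\frac{k(z,w)-|z|^2-|w|^2}2,\qquad k(z,w)=\frac{(|z|^2-|w|^2)^2}{|z-w|^2}.$$

Thus

$$\frac{\operatorname{Re}I}{4\pi^2}=Q(E)W(E)+\int_\Omega g\,d\nu-\frac12\iint_{\Omega\times\Omega}k\,d\nu\,d\nu. \tag{3}$$

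The mean of $|z-w|^{-2}$ over the circle $|w|=r>|z|$ is $(r^2-|z|^2)^{-1}$. Hence

$$\int_{|w|>|z|}k(z,w)\,d\nu(w)=\int_{|z|^2}^\infty(y-|z|^2)e^{-y}\,dy=g(z).$$

By the symmetry of $k$, half of its integral over $\Omega\times\Omega$ equals its integral over $\{(z,w)\in\Omega\times\Omega:|w|>|z|\}$. So (3) yields

$$L(E)^2-Q(E)W(E)\ \ge\ \iint_{z\in\Omega,\ w\in E,\ |w|>|z|}k\,d\nu\,d\nu\ \ge\ 0 .$$

The last domain of integration is open, and $k>0$ on it. If equality holds, this domain is empty. With $r=\sup_E|w|$ we then have $E\subset\{|z|<r\}\subset\overline E$. Since $E$ is smooth, $E=\{|z|<r\}$. ∎

### 2.2. The torsion function

The *torsion function* of a smooth set $E$ is the solution $\tau\in C^\infty(\overline E)$ of

$$\Delta\tau=-4\ \text{ in }E,\qquad \tau=0\ \text{ on }\partial E.$$

It is positive in $E$.

**Lemma 5.** *For every smooth set $E$,*

$$\frac1{4\pi}\int_{\partial E}g\,|\nabla\tau|\,ds\ \ge\ -Q(E)\log Q(E).$$

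*The inequality is strict unless $E$ is a disc centered at $0$.*

*Proof.* Let $T=\max\tau$. For $0\le r\le T$ put $E_r=\{\tau>r\}$, $q(r)=1-\nu(E_r)$, and

$$M(r)=\nu(E_r)-\int_E(\tau-r)_+(1-|z|^2)\,d\nu .$$

By Sard's theorem, almost every $r\in(0,T)$ is a regular value of $\tau$, and then $E_r$ is a smooth set. For these $r$, and for $r=0$, apply Green's identity on $E_r$ to $g$ and $\tau-r$. Since $\Delta g=4(|z|^2-1)g$, it gives

$$M(r)=\frac1{4\pi}\int_{\partial E_r}g\,|\nabla\tau|\,ds. \tag{4}$$

Because $\Delta\tau\ne0$, at each point one of the two real partial derivatives of $\tau$ has nonzero gradient. The critical set of $\tau$ is therefore locally contained in a smooth curve, and has area zero. By the coarea formula, $q$ and $M$ are absolutely continuous, and for almost every $r$,

$$q'(r)=\frac1\pi\int_{\partial E_r}\frac g{|\nabla\tau|}\,ds,\qquad M'(r)=-q'(r)+W(E_r).$$

By (4), the Cauchy–Schwarz inequality and Lemma 4,

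$$M(r)q'(r)\ge L(E_r)^2\ge q(r)W(E_r).$$

Since $q\ge Q(E)>0$, the function $M/q+\log q$ is absolutely continuous, and

$$\Bigl(\frac Mq+\log q\Bigr)'=\frac{q\,W(E_r)-Mq'}{q^2}\le0\quad\text{a.e.}$$

At $r=T$ we have $M=0$ and $q=1$. Hence $M(0)/q(0)+\log q(0)\ge0$, which is the claim.

If equality holds, Lemma 4 shows that almost every $E_r$ is a centered disc. So is their union $E$. ∎

### 2.3. Comparison with the exterior Green function

Suppose that the exterior $\Omega$ of a smooth set $E$ is connected. Let $G$ be the Green function of $\Omega$ with pole at infinity. It is positive and harmonic in $\Omega$, smooth up to the boundary, zero on $\partial E$, and equal to $\log|z|+O(1)$ at infinity. By Hopf's lemma, $\nabla G\neq0$ on $\partial E$.

**Lemma 6.** *At every point of $\partial E$ we have $|\nabla\tau|\,|\nabla G|\le2$.*

*Proof.* Consider the equilibrium measure

$$d\omega=\frac1{2\pi}|\nabla G|\,ds=\frac1{\pi i}\,\partial G(\zeta)\,d\zeta$$

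on the positively oriented boundary of $E$. Fix $z\in E$ and put $X(\zeta)=(\zeta-z)^{-1}$. The function $\partial G$ is holomorphic in $\Omega$ and equals $1/(2\zeta)+O(|\zeta|^{-2})$ at infinity. Moving the contour to infinity gives

$$\int d\omega=1,\qquad\int X\,d\omega=\int X^2\,d\omega=0 .$$

Thus $1,X,\overline X$ are pairwise orthogonal in $L^2(\omega)$.

Define $S(z)=\int|X|^2\,d\omega$. Differentiating in $z$,

$$\partial S=\int|X|^2X\,d\omega,\qquad\partial\bar\partial S=\int|X|^4\,d\omega .$$

Bessel's inequality for the function $|X|^2$ and the system $1,X,\overline X$ now reads

$$\partial\bar\partial S\ge S^2+\frac{2|\partial S|^2}S .$$

Therefore

$$\Delta\frac1S=4\Bigl(-\frac{\partial\bar\partial S}{S^2}+\frac{2|\partial S|^2}{S^3}\Bigr)\le-4 .$$

So $1/S-\tau$ is superharmonic in $E$, with nonnegative lower limits at the boundary. By the minimum principle, $\tau S\le1$ in $E$.

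Fix $\zeta_0\in\partial E$, and let $z_\varepsilon$ be the point at distance $\varepsilon$ from $\zeta_0$ along the inner normal. Parametrize the boundary by arc length, with $\zeta(0)=\zeta_0$. For each real $y$ we have $\varepsilon^{-2}|\zeta(\varepsilon y)-z_\varepsilon|^2\to1+y^2$. Fatou's lemma gives

$$\liminf_{\varepsilon\downarrow0}\varepsilon S(z_\varepsilon)\ge\frac{|\nabla G(\zeta_0)|}{2\pi}\int_{\mathbb R}\frac{dy}{1+y^2}=\frac{|\nabla G(\zeta_0)|}2 .$$

Since $\tau(z_\varepsilon)/\varepsilon\to|\nabla\tau(\zeta_0)|$, the lemma follows from $\tau S\le1$. ∎

Combining Lemmas 5 and 6 gives the planar inequality.

**Proposition 7.** *If $E$ is a smooth set with connected exterior, then*

$$\frac1\pi\int_{\partial E}\frac g{|\nabla G|}\,ds\ \ge\ -2\,Q(E)\log Q(E).$$

*The inequality is strict unless $E$ is a disc centered at $0$.*

## 3. Localization

Let $\xi$ have law $\nu$. A *needle* is the law $\mu_{x,b}$ of $x+\xi b$, where $x,b\in\mathbb C^n$ and $|b|\le1$. We allow $b=0$.

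**Lemma 8.** *Let $f_1,f_2:\mathbb C^n\to[0,1]$ be uniformly continuous, and let $\Theta:[0,1]\to\mathbb R$ be continuous. For a probability measure $\mu$ put*

$$J(\mu)=\int f_2\,d\mu-\Theta\Bigl(\int f_1\,d\mu\Bigr).$$

*For every $\varepsilon>0$ there is a needle such that*

$$J(\mu_{x,b})-\varepsilon|x|^2\ge J(\nu_n)-(2n+1)\varepsilon .$$

*Proof.* Mollify $f_1,f_2$ and approximate $\Theta$ by a polynomial, so that $J$ changes by at most $\varepsilon/2$, uniformly in $\mu$. It then suffices to prove the claim with $2n$ in place of $2n+1$, assuming that $\Theta$ is a polynomial and that the $f_j$ have bounded derivatives of all orders.

Let $Z$ have law $\nu_n$. For $x\in\mathbb C^n$ and a Hermitian matrix $0\le\Sigma\le \mathrm{Id}$, define

$$F_j(x,\Sigma)=\mathbb E f_j(x+\Sigma^{1/2}Z),\qquad \Phi=F_2-\Theta(F_1)-\varepsilon\bigl(|x|^2+2\operatorname{tr}\Sigma\bigr).$$

The $F_j$ and their $x$-derivatives are bounded and jointly continuous in $(x,\Sigma)$. In particular, $\Phi$ attains its maximum at some point $(x,\Sigma)$. We claim that $\operatorname{rank}\Sigma\le1$.

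Suppose not. The real differential $D_xF_1(x,\Sigma)$ is the real part of a complex linear functional. Since the range of $\Sigma$ has complex dimension at least two, it contains a unit vector $v$ such that $D_xF_1(x,\Sigma)$ vanishes on $\mathbb Cv$. For small $\delta>0$, the matrix $\Sigma_\delta=\Sigma-\delta vv^*$ satisfies $0\le\Sigma_\delta\le\mathrm{Id}$. Put $x_\delta=x+\sqrt\delta\,\xi v$. Covariances of independent complex Gaussian vectors add, so

$$\mathbb E F_j(x_\delta,\Sigma_\delta)=F_j(x,\Sigma),\qquad j=1,2 .$$

By Taylor's formula, the random variable $Y=F_1(x_\delta,\Sigma_\delta)$ satisfies

$$Y=F_1(x,\Sigma_\delta)+\sqrt\delta\,D_xF_1(x,\Sigma_\delta)[\xi v]+O(\delta|\xi|^2).$$

The choice of $v$ and the continuity of $D_xF_1$ give $\operatorname{Var}Y=o(\delta)$. Hence $\mathbb E\,\Theta(Y)=\Theta(\mathbb EY)+o(\delta)$. Also,

$$\mathbb E|x_\delta|^2+2\operatorname{tr}\Sigma_\delta=|x|^2+2\operatorname{tr}\Sigma-\delta .$$

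Altogether $\mathbb E\,\Phi(x_\delta,\Sigma_\delta)=\Phi(x,\Sigma)+\varepsilon\delta+o(\delta)$. This contradicts maximality.

Thus $\Sigma=bb^*$ with $|b|\le1$, and

$$J(\mu_{x,b})-\varepsilon|x|^2\ge\Phi(x,\Sigma)\ge\Phi(0,\mathrm{Id})=J(\nu_n)-2n\varepsilon .\qquad∎$$

## 4. Proof of Theorem 1

**Step 1: $n=1$, and $u$ is smooth and tends to $+\infty$ at infinity.**

Put $H(a)=-\log\nu(u>a)$. This is a finite nondecreasing function.

Let $a>\min u$ be a regular value of $u$. Then $E=\{u<a\}$ is a smooth set. By the maximum principle its exterior $\{u>a\}$ has no bounded component, so it is connected. Let $G$ be its Green function with pole at infinity.

In the exterior, $u-a-G$ is subharmonic and bounded above, and it vanishes on $\partial E$. The singularity at infinity is removable, so $u-a\le G$. Comparing normal derivatives gives $|\nabla u|\le|\nabla G|$ on $\partial E$. By the coarea formula and Proposition 7,

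$$H'(a)=\frac1{\pi Q(E)}\int_{\partial E}\frac g{|\nabla u|}\,ds\ge-2\log Q(E)=2H(a).$$

By Sard's theorem this holds for almost every $a>\min u$.

The increment of a nondecreasing function is at least the integral of its derivative. If $H(a)>0$, applying this to $\log H$ gives $H(a+\log t)\ge t^2H(a)$. If $H(a)=0$, that inequality is trivial. This proves (1).

**Step 2: $n$ is arbitrary, and $u$ is smooth and tends to $+\infty$ at infinity.**

Inequality (1) holds with any needle $\mu_{x,b}$ in place of $\nu_n$. For $b\ne0$, apply Step 1 to $z\mapsto u(x+zb)$. For $b=0$ it is trivial.

Let $\chi_j(s)=\min(1,js_+)$, and take

$$f_1=\chi_j(u-a+1/j),\qquad f_2=\chi_j(u-a-\log t),\qquad\Theta(y)=y^{t^2}.$$

Both $f_1$ and $f_2$ are continuous and equal to $1$ outside a compact set, so they are uniformly continuous. Since $f_1\ge\mathbf 1_{\{u>a\}}$ and $f_2\le\mathbf 1_{\{u>a+\log t\}}$, we have $J\le0$ on all needles. Lemma 8 gives $J(\nu_n)\le0$. Letting $j\to\infty$,

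$$\nu_n(u>a+\log t)\le\nu_n(u\ge a)^{t^2}. \tag{5}$$

**Step 3: the general case.**

Let $\eta_j$ be a smooth radial probability density supported in the ball of radius $1/j$. Put

$$u_j=\Bigl(1-\frac1j\Bigr)\bigl(\max(u,-j)*\eta_j\bigr)+\frac1{2j}\log(1+|z|^2).$$

Each $u_j$ is smooth, belongs to $\mathcal L(\mathbb C^n)$, and tends to $+\infty$ at infinity. The sub-mean value property and upper semicontinuity give $u_j\to u$ pointwise. For $a'>a$, Fatou's lemma and (5) yield

$$\begin{aligned}\nu_n(u>a'+\log t)&\le\liminf_j\nu_n(u_j>a'+\log t)\le\limsup_j\nu_n(u_j\ge a')^{t^2}\\&\le\nu_n(u\ge a')^{t^2}\le\nu_n(u>a)^{t^2}.\end{aligned}$$

Letting $a'\downarrow a$ proves (1). ∎

Applying (1) at levels increasing to $a$ also gives

$$\nu_n(u\ge a+\log t)\le\nu_n(u\ge a)^{t^2}. \tag{6}$$

## 5. Proof of Theorem 2

### 5.1. The inequalities

Suppose that $\log h$ is plurisubharmonic and $h(\lambda z)=|\lambda|h(z)$. Then $h$ is bounded on the unit sphere, so $\log h\in\mathcal L(\mathbb C^n)$.

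**(a)** We may assume $\nu_n(K)>0$. Then $0$ is an interior point of $K$, and $K=\{h\le1\}$ for a complex seminorm $h$. By the Hahn–Banach theorem, $\log h$ is a supremum of functions $\log|\ell|$ with $\ell$ complex linear. It is upper semicontinuous, hence plurisubharmonic. Apply (1) to $\log h$ with $a=0$.

**(b)** A balanced domain has the form $\{h<1\}$, where $h$ is its Minkowski functional. It is pseudoconvex if and only if $\log h$ is plurisubharmonic [JP, §2.2]. Apply (6) with $a=0$.

**(c)** We use the tensorization argument of Block and Savits [BS]. The variables $Y_j=h_j(z^j)$ are independent under the Gaussian measure. By (1) and (6),

$$\mathbb P(Y_j/t\in A)^{1/t^2}\le\mathbb P(Y_j\in A)$$

for every open or closed half-line $A\subset[0,\infty)$. The case $A=(0,\infty)$ follows by a limit, and $A=[0,\infty)$ is trivial. If $\varphi\ge0$ is bounded and nondecreasing, Minkowski's inequality gives

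$$\|\varphi(Y_j/t)\|_{t^2}\le\int_0^\infty\mathbb P\bigl(\varphi(Y_j/t)>s\bigr)^{1/t^2}ds\le\mathbb E\varphi(Y_j). \tag{7}$$

Now let $\varphi\geq0$ be a bounded Borel function of $k$ variables, nondecreasing in each. Write $Y=(Y_1,Y')$ and $\psi(y')=\mathbb E\varphi(Y_1,y')$. Apply (7) conditionally on $Y'$, and then use induction on $k$:

$$\|\varphi(Y/t)\|_{t^2}\le\|\psi(Y'/t)\|_{t^2}\le\mathbb E\psi(Y')=\mathbb E\varphi(Y).$$

The choice $\varphi=1-\mathbf 1_D$ gives (S).

### 5.2. Equality in (a)

Let $K=\{h\le1\}$ with $h$ a seminorm. Suppose that $\theta=\nu_n(h>1)$ lies in $(0,1)$ and that $\nu_n(h>t)=\theta^{t^2}$ for some $t>1$. Define $\rho>0$ by $\theta=e^{-\rho^2}$.

**An extremal needle.** Let $J_j$ be the functional of Lemma 8 for

$$f_{1,j}=\chi_j(h-1+1/j),\qquad f_{2,j}=\chi_j(h-t),\qquad\Theta(y)=y^{t^2}+(y-\theta)^2 .$$

Since $\nu_n(h=1)=0$, we have $J_j(\nu_n)\to0$. Apply Lemma 8 with $\varepsilon_j=|J_j(\nu_n)|+1/j$ to obtain needles $\mu_j=\mu_{x_j,b_j}$. With $\alpha_j=\int f_{1,j}\,d\mu_j$ and $\beta_j=\int f_{2,j}\,d\mu_j$, its conclusion gives

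$$(\alpha_j^{t^2}-\beta_j)+(\alpha_j-\theta)^2+\varepsilon_j|x_j|^2\le(2n+2)\varepsilon_j .$$

The first term is nonnegative by Theorem 1 in dimension one. Therefore $(x_j)$ is bounded, $\alpha_j\to\theta$ and $\beta_j\to\theta^{t^2}$.

Pass to a subsequence along which $(x_j,b_j)\to(x,b)$. Then $|b|\le1$ and $\mu_j\to\mu_{x,b}$ weakly. Put $v(z)=\log h(x+zb)$, a function in $\mathcal L(\mathbb C)$. Since $\mu_j(h>1)\le\alpha_j$ and $\mu_j(h\ge t)\ge\beta_j$, the portmanteau theorem gives

$$\nu(v>0)\le\theta,\qquad\nu(v\ge\log t)\ge\theta^{t^2}.$$

By Theorem 1, the function $s\mapsto-e^{-2s}\log\nu(v>s)$ is nondecreasing. It is at least $\rho^2$ at $s=0$, and its limit as $s\uparrow\log t$ is at most $\rho^2$. Hence

$$\nu(v>s)=\exp(-\rho^2e^{2s})\qquad(0\le s<\log t). \tag{8}$$

**Identification of $v$.** By (8), $v$ is not constant, so $h(b)>0$. Thus $C=\{v\le0\}$ is a compact convex set, of measure $1-\theta>0$. Let $\Psi$ map $\mathbb C\setminus C$ conformally onto $\{|\zeta|>1\}$, fixing infinity. Put $G=\log|\Psi|$ outside $C$ and $G=0$ on $C$.

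Then $G\in\mathcal L(\mathbb C)$ and $\nu(G>0)=\theta$. The maximum principle gives $v\le G$. By (8) and Theorem 1 applied to $G$,

$$\nu(G>s)=\nu(v>s)=\exp(-\rho^2e^{2s})\qquad(0<s<\log t). \tag{9}$$

For these $s$, the set $\{G<s\}$ is smooth, and its exterior is connected and has Green function $G-s$. Differentiating (9) shows that this set gives equality in Proposition 7. It is therefore a centered disc, whose radius is $\rho e^s$ by (9). It follows that $C=\{|z|\le\rho\}$ and $G=\log(|z|/\rho)$ outside $C$.

By (9), $\{v>s\}$ has full measure in $\{|z|>\rho e^s\}$. By continuity, $v\ge s$ on the circle $|z|=\rho e^s$. So the subharmonic function $v-G\le0$ attains the value $0$ in $\{|z|>\rho\}$, and hence vanishes there identically. Consequently

$$h(b)=\lim_{z\to\infty}\frac{h(x+zb)}{|z|}=\frac1\rho .$$

**Conclusion.** Choose a complex linear functional $\ell$ with $|\ell|\le h$ and $\ell(b)=1/\rho$. Since $|b|\le1$, its Euclidean norm satisfies $\|\ell\|\ge1/\rho$. The cylinder $\{|\ell|\le1\}$ contains $K$ and has measure

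$$1-e^{-1/\|\ell\|^2}\le1-e^{-\rho^2}=\nu_n(K).$$

Thus $K$ is a closed subset of full measure in this cylinder, and so equals it. ∎

## 6. Proof of Theorem 3

We use a single-crossing argument, as in [LO]. Let $Y=e^u$, regarded as a random variable under $\nu_n$. Then $0<Y<\infty$ almost surely. By Theorem 1, the function

$$r\mapsto-r^{-2}\log\mathbb P(Y>r)\in[0,\infty]$$

is nondecreasing on $(0,\infty)$. In particular, $\mathbb P(Y\le r)=O(r^2)$ as $r\to0$, and $Y$ has a Gaussian upper tail. So $\|Y\|_p$ is positive, finite and continuous in $p$ for $p>-2$. Note also that $\|\,|\xi|\,\|_p=c_p$.

By continuity it suffices to compare nonzero exponents $-2<p<q$. Add a constant to $u$ so that $\|Y\|_p=c_p$, and put

$$\Lambda(r)=\mathbb P(Y>r)-e^{-r^2}.$$

For every nonzero $s>-2$,

$$\frac{\mathbb EY^s-\mathbb E|\xi|^s}s=\int_0^\infty r^{s-1}\Lambda(r)\,dr. \tag{10}$$

By the monotonicity above, there is $r_*\in[0,\infty]$ such that $\Lambda\ge0$ on $(0,r_*)$ and $\Lambda\le0$ on $(r_*,\infty)$. The integral (10) vanishes for $s=p$. If $r_*$ is $0$ or $\infty$, this forces $\Lambda=0$ almost everywhere, and then $\|Y\|_q=c_q$. Otherwise

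$$\frac{\mathbb EY^q-\mathbb E|\xi|^q}q=\int_0^\infty\bigl(r^{q-p}-r_*^{q-p}\bigr)r^{p-1}\Lambda(r)\,dr\le0 .$$

For either sign of $q$, this means $\|Y\|_q\le c_q$. This proves the first assertion.

Finally, $u=\frac1d\log\|P\|$ belongs to $\mathcal L(\mathbb C^n)$. Applying the first assertion with the exponents $dp$ and $dq$ gives (2). ∎
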